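\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}

\title[Stein surfaces and Lefschetz fibrations of genus six]{Every Stein
surface admits a Lefschetz fibration of genus six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every compact Stein surface is deformation equivalent to the
total space of a Lefschetz fibration over the disk whose fiber has genus~6.
In particular, every Stein fillable contact 3-manifold is supported by a
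genus~6 open book whose monodromy is a product of positive Dehn twists.
\end{abstract}

\maketitle

\section{Introduction}

A compact Stein surface can be encoded by a finite list of curves on a surface
with boundary, namely the vanishing cycles of a Lefschetz fibration over the
disk \cite{AO,GP,LP}. This description is far from unique, and it is natural
to ask how simple the fiber can be made. Its first Betti number cannot be
bounded, since the fiber carries the fundamental group of the total space.
This says nothing about its genus, because the fiber may have many boundary
components.

The general existence theorems give no uniform bound on the genus. Planar
fibers are very restrictive: they force the intersection form to be negative
definite \cite{Etnyre}. Genus~1 suffices for certain families, such as the
cotangent disk bundles of closed oriented surfaces \cite{OO}. For contact
3-manifolds, the corresponding question is whether the support genus of Etnyre
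and Ozbagci \cite{EO} can be large. Breen, Roy and Wang \cite{BRW} recently
proposed a version of this question adapted to fillings. They define the
{\em Weinstein support genus} of a Stein fillable contact 3-manifold to be the
smallest genus of a supporting open book with a positive allowable
factorization. A bound on the support genus does not by itself bound this
invariant. Indeed, in contrast with the planar case \cite{Wendl}, an open book
of higher genus can support a Stein fillable contact structure without having
any positive factorization \cite{BEV,Wand}.

In this paper, we prove that {\em every compact Stein surface admits, up to
deformation, a Lefschetz fibration of genus}~6; see Theorem \ref{thm:main}.
Thus the Weinstein support genus never exceeds~6, and this bound can be
achieved by any prescribed Stein filling. To our knowledge no universal bound
was known for either problem. We do not determine the best possible constant.

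The proof uses only Hurwitz moves and stabilizations. Think of the fiber as a
ribbon graph, and of the position of a vanishing cycle in the list as a time.
In \S \ref{s:criterion} we show that the genus can be lowered to $g$ whenever
the graph can be drawn on a surface of genus $g$ so that two edges cross only
if they are used during suitably nested or disjoint periods of time. In
\S \ref{s:renew} we stabilize a given fibration so that its edges are
constantly replaced by new ones. At each moment the current edges form a chain
of tori, of which only two neighbors are in use. We then store the idle tori
on top of each other in two piles, one at each end of a surface of genus~6,
much as the tape of a Turing machine is classically simulated by two stacks.

The main difficulty is that positivity forces each new edge to veer to the
left of the one it replaces, whereas the tori must travel back and forth
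between the piles. In \S \ref{s:move} we use the order~6 symmetry of the fiber
surface of the $(3,6)$ torus link to show that this veering can be traded for
spiraling around two curves. In \S \ref{s:main} we place these curves where the
spirals do no harm, and complete the proof.

\section{Lefschetz fibrations and stabilization}

\subsection{Factorizations}
All surfaces are oriented, and all Stein surfaces are compact and connected.
We write $\tau_c$ for the right-handed Dehn twist about a curve $c$, and
$\Map(F)$ for the mapping class group of $F$ relative to its boundary.

By a {\em factorization} we mean a compact connected surface $F$ with nonempty
boundary, together with a list $(c_1,\dots,c_r)$ of simple closed curves that
are nonzero in $H_1(F)$. It determines an allowable Lefschetz fibration over
the disk with fiber $F$ and vanishing cycles $c_i$. The total space carries a
Stein structure, well defined up to deformation, whose contact boundary is
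supported by the open book with monodromy $\tau_{c_1}\cdots\tau_{c_r}$.
Conversely, every Stein surface is deformation equivalent to one obtained in
this way. Moreover, the deformation class is unchanged by diffeomorphisms of
$F$, isotopies of the curves, cyclic permutations of the list, and the
following operations and their inverses:
\begin{itemize}
\item {\em Hurwitz move:} replace two consecutive curves $(c,c')$ by
$(\tau_c(c'),c)$;
\item {\em stabilization:} attach a band to $F$, and insert anywhere in the
list a curve that crosses the cocore of this band exactly once.
\end{itemize}
See \cite{AO,GP,LVW,LP} for these facts. We call two factorizations
{\em equivalent} if they are related by such operations. To {\em stabilize
along} a properly embedded arc means to attach the band at its endpoints, the
new curve being the union of the arc and the core of the band.

A {\em block} is a set of consecutive curves in the list. Moving a curve $z$
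from just before a block to just after it applies $\tau_z$ to the block, and
moving it the other way applies $\tau_z^{-1}$.

\subsection{Sliding a foot}
We refer to the two attaching intervals of a band as its {\em feet}. The next
lemma is a combinatorial form of the familiar fact that the foot of a Weinstein
1-handle can be moved by an isotopy.

\begin{lemma}\label{l:slide}
Let $F$ be obtained from $F_0$ by attaching a band $e$, with one foot at $p$.
Let $B$ be a block containing all the curves that run through $e$. Let
$\alpha\subset F_0$ be an embedded arc from a boundary point next to $p$ to a
boundary point $q$, disjoint from the curves in $B$. Move the foot of $e$ from
$p$ to $q$, and extend the curves that run through $e$ along $\alpha$. The
resulting factorization is equivalent to the original one.
\end{lemma}

Note that $\alpha$ may cross the curves outside of $B$.

\proof
Prolong $\alpha$ across the mouth of $e$, so that it starts on the other side
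of $p$, and stabilize along this arc. Call the new band $f$ and the new curve
$z$. The curves in $B$ meet $z$ only at the mouth of $e$. Insert $z$ next to
$B$ and move it across $B$, choosing the direction so that the strands coming
out of $e$ now turn toward the adjacent foot of $f$. They run through $f$ to
$q$, come back along $\alpha$, and continue as before.

Consider the short arc in $F_0$ that cuts off the two adjacent feet of $e$ and
$f$. It is crossed once by $z$, and by no other curve. Destabilizing along it
removes $z$ and joins $e$ and $f$ into a single band ending at $q$.
\endproof

\section{A criterion for lowering the genus}\label{s:criterion}

Suppose that the fiber $F$ is presented as a ribbon graph, i.e.\ as a union of
disks (vertices) and bands (edges). We say that an edge $e$ is {\em used at
time} $t$ if $c_t$ runs through it. Assume that every edge is used, and let
$I(e)$ be the interval from the first to the last time at which $e$ is used.

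\begin{definition}
A {\em drawing} of $F$ on a closed surface $\Sigma$ consists of disjoint
orientation-preserving embeddings of the vertices, and for each edge, an
embedded arc in the complement of the vertices joining its two feet. The arcs
of different edges may intersect. The drawing is {\em nested} if there is a
spanning tree $\T$ whose edges have disjoint arcs, such that the following
holds:
\begin{enumerate}
\item[$(*)$] if the arcs of two distinct edges $e,f$ intersect, and $f$ is used
at some time in $I(e)$, then $f\notin\T$ and $I(f)\subsetneq I(e)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{p:criterion}
If $F$ has a nested drawing on a closed surface of genus $g$, then the
factorization is equivalent to one whose fiber has genus $g$.
\end{proposition}

\proof
The vertices and the thickened arcs of $\T$ form a disk $D\subset\Sigma$. For
each edge $e\notin\T$, make two small holes in $\Sigma$ on the arc of $e$, one
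near each end. We place them so that the short stubs joining them to the
vertices meet no other arc. Make one more small hole $h_\infty$ in a collar
outside $D$, away from all the arcs. For each $e\notin\T$, attach a band
joining its two holes. The curves $c_t$ can be drawn on the resulting surface,
running through $D$, the stubs and the bands. At the beginning of the list we
add a chain of $2g$ curves lying away from $D$ and its collar, and a curve
around each hole other than $h_\infty$.

This factorization is equivalent to the original one. Indeed, apply Lemma
\ref{l:slide}, with $B$ consisting of all the $c_t$, to move all the feet to
$h_\infty$ along disjoint arcs in the collar. The fiber becomes a boundary
connected sum of $F$ with some annuli and a genus $g$ surface with one boundary
component. These summands and their curves are removed by destabilizations.

Return to the factorization of the first paragraph, and treat the edges
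$e\notin\T$ in order of decreasing length of $I(e)$. For each of them, move one
foot of its band along the arc of $e$, from one of its holes to the other. To
see that Lemma \ref{l:slide} applies, take $B=\{c_t: t\in I(e)\}$. Outside of
the vertices, stubs and bands, these curves run only along the arcs of edges
$f$ which are used at a time in $I(e)$, and which belong to $\T$ or have
already been treated. By $(*)$, these arcs are disjoint from that of $e$.

At the end, each band has both feet on the same hole, and no hole carries more
than one band. Each band thus divides a hole in two, and the fiber has
genus~$g$.
\endproof

\section{Renewing the edges of the fiber}\label{s:renew}

\subsection{A chain of tori}
Let $\Gamma$ be the ribbon graph with vertices $v_0,\dots,v_n$, $n\ge 3$, in
which $v_{j-1}$ and $v_j$ are joined by three edges $e_j^1,e_j^2,e_j^3$, and the
counterclockwise order at $v_j$ is
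\begin{equation}\label{eq:order}
e_j^1,\ e_j^2,\ e_j^3,\ e_{j+1}^1,\ e_{j+1}^2,\ e_{j+1}^3
\end{equation}
(omitting the edges that do not exist when $j=0$ or $n$). The three edges
$e_j^i$ form a one-holed torus $\Theta_j$, and $\Gamma$ is a surface of genus
$n$ with one boundary component.

Let $x_j$ be the curve formed by $e_j^1,e_j^2$, and $y_j$ the curve formed by
$e_j^2,e_j^3$. The edges $e_j^1,e_j^2,e_{j+1}^1,e_{j+1}^2$ form a pair of pants,
bounded by $x_j$, $x_{j+1}$ and a third curve $d_j$. The curves $x_j,y_j,d_j$
form the standard Lickorish system, and their twists generate $\Map(\Gamma)$;
see \cite[\S 4.4]{FM}.

\begin{lemma}\label{l:monoid}
For either sign $\epsilon=\pm1$, the monoid generated by the
$\tau_{x_j}^\epsilon,\tau_{y_j}^\epsilon,\tau_{d_j}^\epsilon$ acts transitively
on the isotopy classes of nonseparating curves in $\Gamma$.
\end{lemma}

\proof
We work modulo the boundary twist, which acts trivially on closed curves. The
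curves $x_1,y_1,d_1,y_2,\dots,d_{n-1},y_n$ form a chain. If $\rho$ is the
product of their twists, then $\rho^{4n+2}=1$ by the chain relation, so these
twists are invertible in the monoid. A neighborhood of $x_1\cup y_1\cup d_1$ is
bounded by $x_2$ and its image $x_2'$ under the hyperelliptic involution
$\rho^{2n+1}$. Hence $\tau_{x_2'}^\epsilon$ belongs to the monoid, and the
relation $\tau_{x_2}\tau_{x_2'}=(\tau_{x_1}\tau_{y_1}\tau_{d_1})^4$ shows that
$\tau_{x_2}^\epsilon$ is invertible too. The monoid thus contains the Humphries
generators and their inverses, and is the whole group.
\endproof

\subsection{Renewals}\label{ss:steps}
Start with a factorization with fiber $\Gamma$. We will modify it step by step
within its equivalence class. At each stage the fiber is a ribbon graph with
vertices $v_0,\dots,v_n$, whose edges are either {\em live} or {\em dead}. The
list of curves is divided into an initial block, the {\em past}, and a final
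block, the {\em future}. The future curves use only live edges. Initially all
edges are live and the past is empty. There will always be three live edges
from $v_{j-1}$ to $v_j$, and we keep the notation $\Theta_j$ for them.

There are three kinds of steps. Each appends one curve to the past, and leaves
the earlier curves unchanged.

\smallskip
{\em Reading.} If the live graph has the cyclic orders \eqref{eq:order} and the
first future curve is isotopic to $x_1$, we isotope it to $x_1$ and declare it
to be past.

\smallskip
{\em Renewal of a live edge $e$.} Stabilize along the cocore of $e$, inserting
the new curve $z$ at the end of the list. Move $z$ across the future, thereby
applying $\tau_z^{-1}$ to it, and declare $z$ to be past. A future curve
traveling along $e$ now turns left into the new band $e'$, and comes back to
$e$ from the right. Slide the feet of $e'$ along the sides of $e$ to the two
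vertices, so that each foot of $e'$ comes immediately after the corresponding
foot of $e$ in the counterclockwise order. The curve $z$ runs once through $e$
and once through $e'$, and the future curves use $e'$ exactly as they
previously used $e$. We declare $e$ dead and $e'$ live.

\smallskip
{\em Renewal with a slide.} After a renewal, we may also move one foot of $e'$
along the boundary of the subsurface formed by the other live edges, setting
off counterclockwise and dragging along $z$ and the future curves. We require
that the foot ends at the vertex where it started, and does not pass a foot of
$e$. Motion along $\partial F$ is an isotopy of the attaching map. Passing the
foot of another dead edge is an application of Lemma \ref{l:slide}, with $B$
consisting of $z$ and the future, since none of these curves uses that edge.

\smallskip
We say that a step takes place {\em at} $v_j$, for $1\le j\le n-1$, if the curve
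it appends uses only edges of $\Theta_j\cup\Theta_{j+1}$ (including the new
edge), and any foot that is slid belongs to $v_j$. Readings take place at
$v_1$.

\begin{lemma}\label{l:gate}
There is a sign $\epsilon$ with the following property. Suppose that the live
graph has the cyclic orders \eqref{eq:order}, and let $d$ be one of
$x_j,y_j,d_j,x_{j+1},y_{j+1}$. Then there is a sequence of steps at $v_j$ after
which the live graph is again $\Gamma$, and the future curves have been changed
by $\tau_d^\epsilon$.
\end{lemma}

\proof
Let $\Delta$ be the annulus or pair of pants used to define $d$. By
\eqref{eq:order}, $\Delta$ has a boundary component parallel to $d$ which
passes through $v_{j-1}$ and $v_{j+1}$ only in corners containing no live feet,
and which carries the feet at $v_j$ of all the live edges outside $\Delta$.
There are either two or four such feet.

Move these feet once around this component, without overtaking. We do so one
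foot at a time, each move ending at $v_j$ before the next foot is reached. Each
move can be realized as a renewal with a slide. Indeed, one foot of the edge
being renewed lies just behind the starting point, and the other lies in a
corner that is not visited. Moving all the feet once around a boundary
component of $\Delta$ induces the Dehn twist about it, with a sign that depends
only on the direction of motion.
\endproof

\section{Moving arcs on a surface of genus four}\label{s:move}

We begin with a variant of the usual generation theorem for mapping class
groups.

\begin{lemma}\label{l:generate}
Let $A$ be a connected surface of genus at least $2$, obtained by cutting a
compact surface $A^+$ along a properly embedded arc $e$. Let $z$ be a simple
closed curve crossing $e$ once, such that $A\setminus z$ is connected. Then
$\Map(A^+)$ is generated by the image of $\Map(A)$ and $\tau_z$.
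\end{lemma}

\proof
Let $H$ be the subgroup they generate. By change of coordinates in $A$, it
contains the twist about every curve with the same properties as $z$. Let
$\hat A$ be obtained from $A^+$ by capping off a boundary component $\partial$
containing an endpoint of $e$. If $e$ joins $\partial$ to another component,
then $A$ is isotopic to $\hat A$. Otherwise $e$ closes up to a nonseparating
curve with complement $A$, and the standard generators of $\Map(\hat A)$ can be
taken to be $\tau_z$ and twists in $A$ \cite[\S 4.4]{FM}. In either case $H$
surjects onto $\Map(\hat A)$.

By the Birman exact sequence, the kernel is generated by $\tau_\partial$ and
the maps pushing $\partial$ along generators of $\pi_1(\hat A)$. As generators
we may take simple loops which meet $A$ in a nonseparating arc and, in the
second case, cross the closure of $e$ inside the cap. Up to a power of
$\tau_\partial$, each such push is a product $\tau_{z'}\tau_{z''}^{-1}$, where
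each of $z',z''$ either lies in $A$ or has the same properties as $z$. So
$\Map(A^+)=H\cdot\langle\tau_\partial\rangle$. Since $\tau_\partial$ is central,
$H$ is normal. Hence it contains all twists about nonseparating curves, and
these generate in genus at least~2.
\endproof

Let $Y$ be a compact connected surface of genus 4, with three distinguished
boundary components $a,v,b$ and possibly others. A {\em configuration} consists
of six disjoint labelled arcs, three from $v$ to $a$ and three from $v$ to $b$,
which form the ribbon graph $\Theta_1\cup\Theta_2\subset\Gamma$ when $a,v,b$
are filled in by disks. This graph has one boundary component, so the
complement of a configuration is connected and has genus~2. Isotopies of
configurations may slide the endpoints along the boundary.

A {\em move} replaces one arc by a new arc, disjoint from all six old ones,
each of whose endpoints immediately follows the corresponding old endpoint in
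the counterclockwise order. Pairs of arcs in this position also appear in the
disordered arc complex of \cite{HVW}.

\begin{proposition}\label{p:move}
Given configurations $C$ and $C'$, there is a sequence of moves, replacing each
arc at least once, from $C$ to a configuration isotopic to $C'$.
\end{proposition}

\proof
We first treat the case $C'=C$. Consider the ribbon graph $K$ with vertices
$a,v,b$, edges $p_i$ from $v$ to $a$, and edges $q_i$ from $v$ to $b$, for
$i\in\Z/6$. The cyclic orders are $p_0,\dots,p_5$ at $a$, $q_0,\dots,q_5$ at
$b$, and $p_0,q_0,\dots,p_5,q_5$ at $v$. (This is the fiber surface of the
$(3,6)$ torus link.) It has three boundary components, each running along eight
distinct edges
$$p_i,\ p_{i+1},\ q_{i+1},\ q_{i+2},\ p_{i+3},\ p_{i+4},\ q_{i+4},\ q_{i+5}.$$
Capping them off gives a closed surface of Euler characteristic $3-12+3=-6$,
hence of genus 4. We identify $Y$ with the complement of the vertices and of
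some small disks in the faces. To separate one of the three faces from the
other two requires eight edges, so any seven edges have connected complement.

The arcs $(p_1,p_2,p_3;q_3,q_4,q_5)$ form a configuration. Since $\Map(Y)$ acts
transitively on isotopy classes of configurations, we may assume that it is
$C$. The successive replacements
$$q_5\to q_0,\quad q_4\to q_5,\quad q_3\to q_4,\quad
p_3\to p_4,\quad p_2\to p_3,\quad p_1\to p_2$$
are moves, and together they increase all the indices by one. Six such rounds
bring us back to $C$.

Now let $\M\subset\Map(Y)$ be the set of $\phi$ such that some sequence of
moves leads from $C$ to $\phi(C)$, up to isotopy. This is a submonoid, and it
contains the stabilizer of $C$. A move replacing $e$ by $e'$ takes $C$ to
$\tau_z^{-1}(C)$, where $z$ is a push-off of the closed curve formed by $e$ and
$e'$; it crosses $e$ once and misses the other five arcs. Pulling each of the
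36 moves above back to $C$, we obtain curves $z_1,\dots,z_{36}$ of this kind,
such that each $\tau_{z_i}^{-1}$ lies in $\M$ and
$\tau_{z_1}^{-1}\cdots\tau_{z_{36}}^{-1}$ stabilizes $C$. Therefore each
$\tau_{z_i}$ lies in $\M$ as well.

Every arc of $C$ is crossed by some $z_i$, and the complement of $C\cup z_i$ is
connected, by the observation about seven edges. Cut $Y$ along $C$, and reglue
the six arcs one at a time. Six applications of Lemma \ref{l:generate} show
that the group of invertible elements of $\M$ is all of $\Map(Y)$. So $C'$ can
be reached from $C$. Starting with the 36 moves above ensures that each arc is
replaced.
\endproof

\section{Fibrations of genus six}\label{s:main}

\subsection{Standard positions}
Let $\Sigma$ be a closed surface of genus 6. Place the vertices
$v_0,\dots,v_n$ along an embedded path, and let $\sigma_j$ be the segment from
$v_{j-1}$ to $v_j$. Choose disjoint separating curves
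$\delta_1,\dots,\delta_n$, each with genus 3 on both sides, such that
$\delta_j$ crosses the path only at the midpoint of $\sigma_j$. The {\em left}
side of $\delta_j$ is the one containing $v_0$.

We construct nonseparating curves $\ell_1,\dots,\ell_n$ and two-holed tori
$U_1,\dots,U_{n-1}$ such that:
\begin{itemize}
\item $\ell_j$ lies to the left of $\delta_j$ and crosses $\sigma_j$ once;
\item $U_j$ lies to the left of $\delta_{j+1}$, has boundary
$\ell_j\cup\ell_{j+1}$, and meets $\sigma_j\cup v_j\cup\sigma_{j+1}$ exactly in
the portion between these two curves.
\end{itemize}
Choose $\ell_1$ arbitrarily. Given $\ell_j$, cut the left side of
$\delta_{j+1}$ along $\ell_j$ and $\sigma_j\cup v_j\cup\sigma_{j+1}$. The
result is connected and has genus 2, so it contains a one-holed torus, which we
join to $v_j$ by an arc. Let $U_j$ be a thin neighborhood of this torus and
arc, of $v_j$, and of the part of $\sigma_j$ between $\ell_j$ and $v_j$,
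together with a one-sided collar of $\ell_j$. Its second boundary component is
$\ell_{j+1}$. Note that $U_j$ may overlap the earlier $U_i$ and $\sigma_i$.

Symmetrically, working from the right, we construct nonseparating curves $r_j$
to the right of $\delta_j$, crossing $\sigma_j$ once, and two-holed tori
$U'_j\supset v_j$ to the right of $\delta_j$, with boundary $r_j\cup r_{j+1}$.

We now choose three embeddings of each $\Theta_j$. In all of them, $e_j^2$ is
drawn as $\sigma_j$. The other two edges avoid $\sigma_{j\pm1}$, and near the
vertices they run closely alongside $\sigma_j$, on the sides prescribed by
\eqref{eq:order}.
\begin{itemize}
\item In $\Theta_j^L$, for $j<n$, they run alongside $\sigma_j$ from $v_{j-1}$
to $\ell_j$, and then stay in $U_j$.
\item In $\Theta_j^R$, for $j>1$, they run alongside $\sigma_j$ from $v_j$ to
$r_j$, and then stay in $U'_{j-1}$.
\item In $\Theta_j^H$, they run alongside $\sigma_j$ from $v_{j-1}$ to $\ell_j$
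and from $r_j$ to $v_j$. In between, they avoid $\ell_j$, $r_j$, $U_{j-1}$ and
$U'_j$.
\end{itemize}
Objects whose indices are out of range are omitted. In each case the remaining
parts of the two edges are to be drawn in a connected surface of positive
genus, so they can be chosen disjoint. We use the same symbols for the images
of these embeddings under arbitrary powers of $\tau_{\ell_j}$ (in cases $L$ and
$H$) and $\tau_{r_j}$ (in cases $R$ and $H$), supported in thin annuli.

A drawing of $\Gamma$ is {\em standard with head $k$} if it is
$$\Theta_1^L\cup\dots\cup\Theta_{k-1}^L\cup\Theta_k^H\cup
\Theta_{k+1}^R\cup\dots\cup\Theta_n^R,$$
up to an isotopy supported in thin collars of the vertices. This isotopy may
move the feet, and make all the edges at a vertex spiral around it together.
By construction we have the following two properties.
\begin{enumerate}
\item[(a)] $\Theta_i^L$ lies to the left of $\delta_{i+1}$, and $\Theta_l^R$ to
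the right of $\delta_{l-1}$. In particular they are disjoint if $l\ge i+2$.
\item[(b)] If the head is $j$ or $j+1$, then the six edges of
$\Theta_j\cup\Theta_{j+1}$ are disjoint. Those of $\Theta_j$ run in parallel
from $v_{j-1}$ across $\ell_j$, those of $\Theta_{j+1}$ run in parallel from
$v_{j+1}$ across $r_{j+1}$, and there are no other intersections with
$\ell_j\cup r_{j+1}$.
\end{enumerate}

\subsection{Moving the head}
We draw each edge at the step that creates it. Only its isotopy class relative
to its endpoints, in the complement of the vertices, will be recorded.

\begin{lemma}\label{l:visit}
Suppose that the live graph is $\Gamma$, and that its drawing is standard with
head $j$ or $j+1$. Perform any sequence of steps at $v_j$ that restores the
cyclic orders \eqref{eq:order}. Then we can add further renewals at $v_j$,
without slides, and draw all the new edges, so that:
\begin{enumerate}
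\item each of the six edges of $\Theta_j\cup\Theta_{j+1}$ is renewed at least
once;
\item each new edge is disjoint from the six edges of
$\Theta_j\cup\Theta_{j+1}$ that are live just before it is created;
\item the final drawing of the live graph is standard, with head $j$ or $j+1$
as we please.
\end{enumerate}
\end{lemma}

We call such a sequence of steps a {\em visit} to $v_j$. The added renewals do
not change the future curves, viewed as curves in $\Gamma$.

\proof
Remove from $\Sigma$ the vertices, the thin annuli around $\ell_j$ and
$r_{j+1}$, and the two strips in which the parallel edges in (b) reach these
annuli from $v_{j-1}$ and $v_{j+1}$, together with the collars of these two
vertices. The curves $\ell_j$ and $r_{j+1}$ are nonseparating and lie on
opposite sides of $\delta_j$, so what remains is a connected surface $Y$ of
genus 4. Let $v=\partial v_j$, and let $a,b$ be the boundary circles of the two
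annuli through which the edges enter $Y$. By (b), the six edges form a
configuration in $Y$.

At a renewal, with or without a slide, the new foot at $v_{j\pm1}$ is next to
the old one. Outside $Y$, we draw the new edge parallel to the old one. Inside
$Y$, it has to join two boundary points of the complement of the six live arcs.
This complement is connected, since slides preserve the fact that the ribbon
graph $\Theta_j\cup\Theta_{j+1}$ has one boundary component. So the prescribed
steps can be drawn in accordance with (2).

After these steps we have some configuration $C$. Let $C'$ be the configuration
given by a standard drawing with the desired head. Each of the moves provided
by Proposition \ref{p:move} is the drawing of a renewal, extended outside $Y$
as before. This achieves (1) and (2), and leads to a configuration isotopic to
$C'$. Extend the isotopy over the two annuli and a collar of $v_j$, keeping the
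feet fixed. This only introduces powers of $\tau_{\ell_j}$ in $\Theta_j$,
powers of $\tau_{r_{j+1}}$ in $\Theta_{j+1}$, and spiraling around $v_j$. All
of these are allowed in a standard drawing, which gives (3).
\endproof

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Every compact Stein surface is deformation equivalent to the total space of an
allowable Lefschetz fibration over the disk whose fiber has genus $6$.
\end{theorem}

\proof
Choose a factorization representing the given Stein surface. After stabilizing,
we may assume that its fiber has connected boundary and genus $n\ge3$, and
identify it with $\Gamma$. The vanishing cycles are then nonseparating. Draw
$\Gamma$ in standard position with head 1, with no twisting along the $\ell_j$
and $r_j$. The edges $e_j^2$ of this initial graph form a spanning tree $\T$
with disjoint arcs.

First visit $v_1,\dots,v_{n-1}$ in order, so that every initial edge is
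renewed. Then treat the future curves one at a time. By Lemmas \ref{l:monoid}
and \ref{l:gate}, finitely many visits turn the first future curve into $x_1$,
and we read it during a visit to $v_1$. Whenever the head is in the wrong
place, we move it by visits with no prescribed steps. Consecutive visits are
thus to equal or adjacent vertices.

When the future is empty, we have a factorization equivalent to the original
one, with one curve for each step. Every edge of its fiber is used, and has
been assigned an isotopy class of arcs. Give the complement of the vertices in
$\Sigma$ a hyperbolic metric with geodesic boundary, and represent each class
by the geodesic with the same endpoints. These arcs are embedded, and two of
them are disjoint whenever their classes have disjoint representatives. We
claim that this drawing is nested.

Suppose that the arcs of $e\ne f$ intersect, and that $f$ is used at a time
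$t\in I(e)$, during a visit to $v_j$. Then $f$ is an edge of $\Theta_j$ or
$\Theta_{j+1}$. Both $e$ and $f$ are live just before or just after step $t$.
By (b) and Lemma \ref{l:visit}(2), $e$ cannot also be an edge of $\Theta_j$ or
$\Theta_{j+1}$. Say it is an edge of $\Theta_i$ with $i<j$; the case $i>j+1$ is
symmetric.

The edge $e$ is not used during the present visit, so it is used during both an
earlier and a later one. By Lemma \ref{l:visit}(1), it was created during the
last visit $V_-$ to $v_i$ before $t$, and dies during the first visit $V_+$ to
$v_i$ after $t$. All the visits in between are to the right of $v_i$. Hence the
head is $i+1$ at the end of $V_-$ and at the beginning of $V_+$, and at these
two moments $e$ lies in $\Theta_i^L$.

If $f$ were live at one of these moments, it would lie either in
$\Theta_{i+1}^H$ or in some $\Theta_l^R$ with $l\ge i+2$. It would then be
disjoint from $e$, by (b) or (a) respectively. Therefore $f$ is created after
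$V_-$ and dies before $V_+$. So $f\notin\T$ and $I(f)\subsetneq I(e)$, which
proves $(*)$. The theorem now follows from Proposition \ref{p:criterion}.
\endproof

Passing to the boundary, we obtain:

\begin{corollary}
Every Stein fillable contact $3$-manifold has Weinstein support genus at
most~$6$. More precisely, each of its Stein fillings arises, up to deformation,
from a positive allowable factorization of the monodromy of some supporting
open book of genus~$6$.
\end{corollary}

\begin{remark}
Further stabilizations give fibrations of every genus $g\ge6$. Of the six
handles, four are used in Proposition \ref{p:move}, and the other two carry the
curves $\ell_j$ and $r_{j+1}$ around which the edges spiral. Nothing in our
argument shows that all six are necessary.
\end{remark}

\end{document}
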